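\documentclass[leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
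\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Frequency-uniform stability for acoustic and elastic waves
in low-contrast polyhedral media, and for finite elements on uniform
refinements of an arbitrary mesh}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove that the standard conforming finite element method for
the Helmholtz equation with an absorbing boundary condition is stable, uniformly
in the frequency $\om$, with a fixed number of grid points per wavelength. The
result holds on every Lipschitz polygon or polyhedron, on the uniform refinements
of every initial triangulation, and for every fixed polynomial degree. It also
holds for the elastic Helmholtz equations in the plane, apart from finitely many
explicit values of the ratio of the Lam\'e constants. The known stability theory
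for such meshes requires $\om^{2p+1}h^{2p}$ to be small; we require only that
$\om h$ be small. The coefficients may have small jumps of either sign across the
faces of the initial triangulation. Letting $h\to0$, we find that polyhedral media
of low contrast obey the nontrapping estimate without any monotonicity assumption,
which is false for curved interfaces. The proof does not use a Rellich identity.
It splits the solution according to the direction of propagation, in such a way
that waves grazing an interface are never estimated on that interface.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec-1}

Time-harmonic wave problems arise in acoustics, in seismic imaging and in the
ultrasonic testing of materials. Their discretizations become large and strongly
indefinite as the frequency grows, and then even the invertibility of the discrete
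system is in question. We study that question for the problem
\begin{alignat}{2}
-\ddiv\sigma(u)-\om^2\rho u&=f&&\qquad\text{in }\Om,\label{pde}\\
\sigma(u)\bn+\ii\om Au&=g&&\qquad\text{on }\Gamma:=\partial\Om.\label{bc}
\end{alignat}
Here $\Om\subset\R^d$ is a bounded Lipschitz polygon or polyhedron with outward
normal $\bn$, the frequency is $\om\ge1$, the impedance $A$ is real symmetric
positive definite, and $\sigma(u)=\sC\nabla u$. We consider two reference media,
both of density $\rho=1$:
\begin{itemize}
\item[(A)] the acoustic medium: $d=2,3$, $u$ is scalar, and $\sC_0\nabla u=\nabla u$;
\item[(E)] the elastic medium: $d=2$, $u$ is $\mathbb C^2$-valued, and
$\sC_0\nabla u=\mu(\nabla u+\nabla u^T)+\lambda(\ddiv u)I$ with $\lambda,\mu>0$.
\end{itemize}
The actual coefficients $\sC,\rho$ may be small piecewise constant perturbations
of these.

In practice the mesh size is often chosen so that $\om h$ is a small constant.
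Ihlenburg and Babu\v ska \cite{IB1,IB2} proved that this rule makes the finite
element method stable on uniform grids in one dimension, although the error still
contains a pollution term. For $d\ge2$ the known stability theorems ask for more.
They require $\om^3h^2$ to be small for linear elements \cite{Wu}, and
$\om^{2p+1}h^{2p}$ to be small for elements of degree $p$ \cite{DW,GS}, or else they
let $p$ grow like $\log\om$ \cite{MeS}. Some resolution is necessary, because there
are meshes with a singular Galerkin matrix \cite{BSTV,CS}. Invertibility, without a
frequency-uniform bound, is known for certain meshes \cite{BSTV} and, at each fixed
frequency, for linear elements on almost every mesh \cite{GMS}. Feng and Lorton
\cite{FL}, whose paper is our starting point, name the stability of the standard
method as an open issue. They observe that the stringent mesh conditions rule out
practical coarse spaces in multilevel solvers, and they avoid the issue by adding
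dissipation through an interior penalty discontinuous Galerkin method.

The meshes of a multilevel solver are typically uniform refinements of an
unstructured initial mesh. Such a mesh is periodic inside each initial simplex, but
the lattice changes from one simplex to the next. The numerical phase velocity
therefore jumps by $O((\om h)^{2p})$ across the initial faces, with no control of
the sign. For fixed $\om h$ these jumps cannot be removed by a perturbation
argument, since the relevant norm of the solution operator grows like $\om$. Nor are
small jumps harmless in general. A smooth strictly convex inclusion in which waves
are slower, by however little, traps them by total internal reflection \cite{PV}.
Uniform bounds for \eqref{pde}--\eqref{bc} are known in many homogeneous settings
\cite{CF,BSW}. For nonsmooth interfaces, however, the available ones come from Rellich
identities and need the coefficients to be monotone along rays \cite{MoS,GPS,CN}.

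The purpose of this paper is to show that small jumps across a fixed polyhedral
partition do not destroy stability, whether they are physical or numerical. We prove
that
\[
\om\|u_h\|_{L^2(\Om)}+\|\nabla u_h\|_{L^2(\Om)}
\le C\big(\|f\|_{L^2(\Om)}+\|g\|_{L^2(\Gamma)}\big)
\]
as soon as $\om h$ and the contrast lie below a constant that is independent of
$\om$ (Theorem \ref{thm:main}). The same bound follows for the differential problem
(Corollary \ref{cor:pde}). We assume neither convexity nor star-shapedness, and we
use no elliptic regularity up to the boundary. In case (E) finitely many values of
$\lambda/\mu$ are excluded.

The main difficulty is that a wave running along an interface may be guided by it,
so that its amplitude on the interface is not controlled by its energy flux. We
decompose the solution with Fourier multipliers which, for each face of the initial
mesh, either depend only on the frequency tangent to the face or vanish at all
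grazing frequencies. Near that face, a multiplier of the first kind commutes with the
discrete problem. A multiplier of the second kind has a commutator that involves only
transversal waves, and these are controlled by conservation of energy. The partition
is modelled on Graf's construction in many-body scattering \cite{Graf}, and tangential
symbols play a similar role in Vasy's work on manifolds with corners \cite{Vasy}. We
also borrow the addition of a smoothing operator to the sesquilinear form from
\cite{GS}, superapproximation from \cite{NS}, and conjugation by weights from
\cite{CT}.

Section \ref{sec-2} formulates the scheme and states the results. Section \ref{sec-3}
proves an inf-sup condition and flux estimates for an auxiliary damped problem.
Section \ref{sec-4} constructs the multipliers and estimates their commutators. The
stability estimates are proved in Section \ref{sec-5}, and error estimates are deduced
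in Section \ref{sec-6}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Formulation of the finite element scheme}\label{sec-2}

This section fixes the discrete setting. Let $\cT_0$ be any conforming simplicial
triangulation of $\Om$. By a \emph{face} we mean a closed subsimplex of $\cT_0$ of any
dimension $0,\dots,d$. For a face $Y$ let $\vec Y$ be the linear space parallel to
$Y$. Given an integer $n\ge1$, let $\Lambda_Y\subset\vec Y$ be the lattice generated by
the edge vectors of $Y$ divided by $n$, and put $h:=n^{-1}\max_{K\in\cT_0}\diam K$.

Let $\cT_h$ be a conforming shape regular simplicial refinement of $\cT_0$, with
elements of diameter at most $h$, such that for every $K\in\cT_0$
\begin{equation}\label{mesh}
T\in\cT_h,\quad y\in\Lambda_K,\quad T\subset K,\quad T+y\subset K
\qquad\Longrightarrow\qquad T+y\in\cT_h .
\end{equation}
Uniform refinement has this property. To define it, order the vertices of $\cT_0$, use
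this order to map each $K$ affinely onto $\{n\ge x_1\ge\dots\ge x_d\ge0\}$, and cut
along the hyperplanes $x_i\in\mathbb Z$ and $x_i-x_j\in\mathbb Z$; see \cite{EG}. For
$d=2$ this divides each triangle into $n^2$ congruent ones.

Let $V_h\subset H^1(\Om)$ consist of the continuous complex piecewise polynomials of
degree at most $p$ on $\cT_h$, where $p\ge1$ is fixed. Let $I_h$ be the nodal
interpolant. We assume that $\rho$ is real, that $\sC$ is a real symmetric linear map
on the space of gradients, and that both are constant on each $K\in\cT_0$. Thus weak
anisotropy is allowed. The impedance $A$ is constant on each boundary facet of $\cT_0$.
With $(\cdot,\cdot)$ and $\jb{\cdot,\cdot}_\Gamma$ the inner products of $L^2(\Om)$ and
$L^2(\Gamma)$, set
\[
a(u,v):=(\sC\nabla u,\nabla v)-\om^2(\rho u,v)+\ii\om\jb{Au,v}_\Gamma,\qquad
\|v\|_E^2:=\|\nabla v\|_{L^2(\Om)}^2+\om^2\|v\|_{L^2(\Om)}^2 .
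\]
The finite element solution $u_h\in V_h$ is defined by
\begin{equation}\label{fem}
a(u_h,v_h)=(f,v_h)+\jb{g,v_h}_\Gamma\qquad\forall v_h\in V_h .
\end{equation}

In case (E) we need one more hypothesis. A pressure wave running along a line can excite
shear waves that leave the line at the angle
$\theta_c:=\arccos\sqrt{\mu/(\lambda+2\mu)}$. We assume that
\begin{equation}\label{nonres}
\text{no two edge directions of $\cT_0$ differ by $\theta_c$ or $2\theta_c$ modulo $\pi$.}
\end{equation}
For a given $\cT_0$ this excludes finitely many values of $\lambda/\mu$. If
$\lambda=\mu$, as in the experiments of \cite{FL}, then $\tan\theta_c=\sqrt2$ and
$\tan2\theta_c=-2\sqrt2$. In that case \eqref{nonres} holds whenever the vertices of
$\cT_0$ have rational coordinates.

\begin{theorem}\label{thm:main}
Assume \textup{(A)}, or \textup{(E)} together with \eqref{nonres}. There are constants
$c_0,C>0$, depending only on $\cT_0$, $\sC_0$, $A$, $p$ and the shape regularity of
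$\cT_h$, with the following property. If $\om\ge1$ and
\begin{equation}\label{delta}
\delta:=\om h+\|\sC-\sC_0\|_{L^\infty}+\|\rho-1\|_{L^\infty}\le c_0,
\end{equation}
then \eqref{fem} has a unique solution for all $f\in L^2(\Om)$ and $g\in L^2(\Gamma)$, and
\begin{gather}
\|u_h\|_E+\om\|u_h\|_{L^2(\Gamma)}\le C\big(\|f\|_{L^2(\Om)}+\|g\|_{L^2(\Gamma)}\big),
\label{stab}\\
\inf_{0\ne v\in V_h}\ \sup_{0\ne\varphi\in V_h}
\frac{|a(v,\varphi)|}{\|v\|_E\|\varphi\|_E}\ge\frac1{C\om}.\label{infsup}
\end{gather}
\end{theorem}

\begin{corollary}\label{cor:pde}
Assume \textup{(A)}, or \textup{(E)} together with \eqref{nonres}. If
$\|\sC-\sC_0\|_{L^\infty}+\|\rho-1\|_{L^\infty}$ is smaller than a constant depending
only on $\cT_0$, $\sC_0$ and $A$, then for every $\om\ge1$ problem
\eqref{pde}--\eqref{bc} has a unique weak solution $u\in H^1(\Om)$. It satisfies
\eqref{stab} with $u$ in place of $u_h$.
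\end{corollary}

\begin{remark}
(a) The powers of $\om$ in \eqref{stab} and \eqref{infsup} are those of the continuous
acoustic problem in a homogeneous ball. In a hierarchy of uniform refinements, all levels
that satisfy \eqref{delta} are stable with one constant.

(b) The constant $c_0$ depends on $\cT_0$. It is not explicit, because the proof uses
compactness.

(c) We do not treat elasticity in three dimensions, and we do not know whether
\eqref{nonres} can be dropped. In both situations the frequencies that couple to grazing
pressure waves overlap for different faces, and the construction of Lemma
\ref{lem:symbols} fails.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Inf-sup condition and flux estimates for a damped problem}\label{sec-3}

The estimates of this section do not use \eqref{mesh}.

\subsection{Scaling and weights}
From here until the proof of Theorem \ref{thm:main} at the end of Section \ref{sec-5} we
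dilate space by the factor $R:=\om$ and keep the same names for the dilated objects. Thus
the frequency is $1$, the domain has diameter comparable to $R$, and the mesh size
satisfies $h\le\delta$. Our aim becomes the following estimate for $u\in V_h$:
\begin{equation}\label{aim}
a(u,\varphi)=(f,\varphi)\quad\forall\varphi\in V_h
\qquad\Longrightarrow\qquad\|u\|\le CR\|f\| .
\end{equation}
Functions on $\Om$ are extended by zero, and $\|\cdot\|$ is the norm of $L^2(\R^d)$. The
product $(\cdot,\cdot)$ is always taken over $\Om$. We write $\jb x=(1+|x|^2)^{1/2}$ and
$d_S(x)=\dist(x,S)$.

A \emph{weight} is a positive continuous function such that
$\phi(x)\le N\jb{x-y}^N\phi(y)$ for all $x,y$ and some $N$. Positive constants and the
functions $\jb{d_S}$ are weights. So are sums, products, minima and real powers of
weights. A weight has \emph{scale} $\ell\ge1$ if it is locally $C^{1,1}$ and
$|\nabla\phi|+|\nabla^2\phi|\le N\phi/\ell$. Convolution with $\jb{x/\ell}^{-N-d-1}$ turns
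any weight into a comparable one of scale $\ell$. The constants of comparison depend on
$\ell$, but the new value of $N$ does not. We put
\[
\|v\|_\phi=\|\phi v\|,\qquad
\|v\|_{1,\phi}^2=\int_\Om\phi^2(|v|^2+|\nabla v|^2),\qquad
\|v\|_{\Gamma,\phi}=\|\phi v\|_{L^2(\Gamma)},
\]
and omit $\phi$ when $\phi=1$. Constants $c,C$ are independent of $R$, $n$ and $\delta$, and
depend on a weight only through $N$. Throughout, $\delta$ is assumed to be sufficiently
small. Only finitely many values of $N$ will be needed, so this is a single restriction.

The trace inequality and Korn's second inequality, dilated from the original domain, give
\begin{equation}\label{basic}
\|v\|_{\Gamma,\phi}\le C\|v\|_{1,\phi},\qquad
|a(v,\varphi)|\le C\|v\|_{1,\phi}\|\varphi\|_{1,1/\phi},\qquad
\re a(v,v)+2\|v\|^2\ge c\|v\|_1^2 .
\end{equation}
For $v\in V_h$, a scalar $C^{1,1}$ function $\theta$ and $T\in\cT_h$, we have the
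superapproximation estimate
\begin{equation}\label{super}
\|\theta v-I_h(\theta v)\|_{H^1(T)}
\le Ch\,\big\||\nabla\theta|+|\nabla^2\theta|\big\|_{L^\infty(T)}\|v\|_{H^1(T)} .
\end{equation}
Indeed, let $\theta_1$ be the linear Taylor polynomial of $\theta$ at $x_0\in T$. Modulo
polynomials of degree $p$, the product $\theta v$ equals
$(\theta-\theta(x_0))(v-v(x_0))+(\theta-\theta_1)v(x_0)$. Now use the
$W^{1,\infty}$-stability of $I_h$ and the equivalence of norms on polynomials.

A \emph{symbol} is a smooth scalar or matrix function $\psi(\xi)$ that is bounded together
with all its derivatives. We use the same letter for the Fourier multiplier. The
\emph{spectrum} of a function is the support of its Fourier transform. Multiplication by
$\psi$ preserves every Sobolev space, so
$\|1_Q\psi1_{Q'}\|_{L^2\to L^2}\le C_M\jb{\dist(Q,Q')}^{-M}$ for unit cubes $Q,Q'$ and all
$M$. Summation over cubes yields
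\begin{equation}\label{mult}
\|\psi v\|_\phi\le C\|v\|_\phi,\qquad\text{and}\qquad
\|\phi\,\psi v-\psi(\phi v)\|\le C\ell^{-1}\|v\|_\phi
\quad\text{if $\phi$ has scale $\ell$.}
\end{equation}
For the second bound, subtract from $\phi$ its value at the centre of $Q'$. We shall use the
first bound without comment.

Let $a_0$ be the form $a$ with $\sC_0$ and $1$ in place of $\sC$ and $\rho$. Put
\[
Pv:=-\ddiv(\sC_0\nabla v)-v,\qquad J:=(1-\Delta)^{-1}\qquad\text{on }\R^d .
\]
The Hermitian matrix $P(\xi)$ is singular exactly on
\[
\Sigma_0=\{|\xi|^2\in\cK\},\qquad
\cK=\{1\}\text{ in case (A)},\qquad
\cK=\{(\lambda+2\mu)^{-1},\mu^{-1}\}\text{ in case (E)}.
\]
The operators $JP$ and $\partial^jJ$, $|j|\le2$, are multipliers with symbols as above. In
particular, for an antilinear functional $r$ on $H^2(\R^d)$, the norm $\|Jr\|_\phi$ is
equivalent to the norm dual to $\sum_{|j|\le2}\|\partial^j\varphi\|_{1/\phi}$.

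\begin{lemma}\label{lem:res}
Let $v\in V_h$ and $F\in L^2(\R^d)$ satisfy $a(v,\varphi)=(F,\varphi)$ for all
$\varphi\in V_h$. Then
\begin{equation}\label{resid}
Pv=1_\Om F+\cB v+r\qquad\text{in }H^{-2}(\R^d),
\end{equation}
where
$\cB v(\varphi)=-\jb{v,(\sC_0\nabla\varphi)\bn}_\Gamma-\ii\jb{Av,\varphi}_\Gamma$ and
$r(\varphi)=a_0(v,\varphi)-(F,\varphi)$. For every weight,
\[
\|J\cB v\|_\phi\le C\|v\|_{\Gamma,\phi},\qquad
\|Jr\|_\phi\le C\delta\big(\|v\|_{1,\phi}+\|F\|_\phi\big).
\]
\end{lemma}

\begin{proof}
The identity is Green's formula, and the bound for $\cB$ follows from the trace inequality.
For the last bound write
\[
r(\varphi)=(a_0-a)(v,\varphi)+a(v,\varphi-I_h\varphi)-(F,\varphi-I_h\varphi).
\]
Then use \eqref{basic} and the estimate
$\|\varphi-I_h\varphi\|_{H^1(T)}\le Ch\|\varphi\|_{H^2(T)}$, which holds since $d\le3$.
\end{proof}

\subsection{The damped problem}
Fix $\chi\in C_c^\infty(\R^d)$ with $0\le\chi\le1$ and $\chi=1$ near $\Sigma_0$. Its support
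will be specified after Lemma \ref{lem:symbols}, which does not depend on the results of this
section. Regarding $\chi$ as a multiplier, set
\[
a_\chi(v,\varphi):=a(v,\varphi)+\ii(\chi v,\varphi).
\]
Since $(1-\chi)(JP)^{-1}$ is a symbol,
\begin{equation}\label{offshell}
\|v-\chi v\|\le C\|JPv\|\qquad\forall v\in L^2(\R^d).
\end{equation}

\begin{lemma}\label{lem:infsup}
For every weight $\phi$ and every $v\in V_h$,
\[
\|v\|_{1,\phi}\le C\sup_{0\ne\varphi\in V_h}
\frac{|a_\chi(v,\varphi)|}{\|\varphi\|_{1,1/\phi}} .
\]
\end{lemma}

\begin{proof}
Suppose first that $a_\chi(v,\cdot)=(f,\cdot)$ on $V_h$. The imaginary part of $a_\chi(v,v)$
gives $\|v\|_\Gamma^2+\|\chi v\|^2\le C\|f\|\|v\|$. By \eqref{offshell} and Lemma
\ref{lem:res} with $F=f-\ii\chi v$,
\[
\|v\|\le C\big(\|f\|+\|\chi v\|+\|v\|_\Gamma+\delta\|v\|_1\big).
\]
The real part gives $\|v\|_1\le C(\|v\|+\|f\|)$. Together these imply $\|v\|_1\le C\|f\|$.

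For an arbitrary $v\in V_h$, let $v_1\in V_h$ solve the coercive problem
$a_\chi(v_1,\cdot)+2(v_1,\cdot)=a_\chi(v,\cdot)$. Then $a_\chi(v-v_1,\cdot)=2(v_1,\cdot)$, so
$\|v\|_1\le C\|v_1\|_1$. This proves the lemma for $\phi=1$.

In general we may assume that $\phi$ has a large scale $\ell$. The product rule,
\eqref{super} and \eqref{mult} give
\[
|a_\chi(I_h(\phi v),\varphi)-a_\chi(v,I_h(\phi\varphi))|
\le C\ell^{-1}\|v\|_{1,\phi}\|\varphi\|_1 .
\]
They also give $\|v\|_{1,\phi}\le C\|I_h(\phi v)\|_1$ and
$\|I_h(\phi\varphi)\|_{1,1/\phi}\le C\|\varphi\|_1$. Apply the unweighted estimate to
$I_h(\phi v)$, and take $\ell$ large enough to absorb the error.
\end{proof}

For $f\in L^2(\R^d)$ we can now define $\cR f\in V_h$ by
$a_\chi(\cR f,\varphi)=(f,\varphi)$ for all $\varphi\in V_h$. We also put $\cE f:=Jr$, where
$r$ is the residual in Lemma \ref{lem:res} for $v=\cR f$ and $F=f-\ii\chi v$. Both are
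operators on $L^2(\R^d)$, and for every weight
\begin{equation}\label{local}
\|\cR f\|_{1,\phi}\le C\|f\|_\phi,\qquad\|\cE f\|_\phi\le C\delta\|f\|_\phi .
\end{equation}

\subsection{Flux estimates}
To a function $W\in L^2(\R^d)$ we associate
\begin{equation}\label{defect}
v:=\ii\cR W,\qquad F:=\cD W:=\ii W+\chi\cR W .
\end{equation}
Then
\begin{equation}\label{vF}
a(v,\cdot)=(F,\cdot)\ \text{ on }V_h,\qquad\chi v=W+\ii F,\qquad
\|v\|_{1,\phi}+\|F\|_\phi\le C\|W\|_\phi .
\end{equation}
The energy flux of $v$ is the real vector field $\mathbf j$ on $\Om$ defined by
$\mathbf j\cdot\nu=\im\big((\sigma(v)\nu)\cdot\bar v\big)$ for $\nu\in\R^d$.

\begin{lemma}\label{lem:flux}
Let $W,v,F$ be related by \eqref{defect}.

\textup{(a)} If $m$ is real, $\phi$ is a weight and $|\nabla m|+|\nabla^2m|\le C\phi^2$, then
\[
\Big|\int_\Om\mathbf j\cdot\nabla m+\jb{mAv,v}_\Gamma\Big|
\le\int_\Om|m||F||v|+Ch\|W\|_\phi^2 .
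\]

\textup{(b)} For each $c_1>0$ there is $\ell_0$ with the following property. If $|\nu|=1$, the
spectrum of $W$ lies in $\{\xi\cdot\nu\ge c_1\}$, and $\phi$ has scale $\ell\ge\ell_0$, then
\[
c\|W\|_\phi^2\le\int_\Om\phi^2\,\mathbf j\cdot\nu
+C\big(\|F\|_\phi^2+\|v\|_{\Gamma,\phi}^2\big),
\]
where $c$ and $C$ do not depend on $\ell$.

\textup{(c)} Under the same condition on the spectrum, for every $t\in\R$,
\[
\|\jb{x\cdot\nu-t}^{-1}W\|^2+R^{-1}\|W\|^2\le C\int_\Om|F||v|+C\|F\|^2 .
\]
\end{lemma}

\begin{proof}
(a) The expression inside the absolute value is $\im a(v,mv)$. Test the equation in
\eqref{vF} with $I_h(mv)$, and note that $\|mv-I_h(mv)\|_{1,1/\phi}\le Ch\|v\|_{1,\phi}$ by
\eqref{super}.

(b) Let $q$ be a smooth function of $\xi\cdot\nu$ that equals $1$ for $\xi\cdot\nu\le c_1/2$
and $0$ for $\xi\cdot\nu\ge c_1$. Put $z=\phi v$ and
\[
e=\|F\|_\phi+\|v\|_{\Gamma,\phi}+(\delta+\ell^{-1})\|W\|_\phi .
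\]
By \eqref{vF} we have $q\chi v=\ii qF$. Hence Lemma \ref{lem:res}, \eqref{mult} and
\eqref{offshell} give
\[
\|q\chi z\|+\|JPz\|+\|z-\chi z\|\le Ce .
\]
Since $\|z\|_1\le C\|W\|_\phi$, it follows that
\[
\int_\Om\phi^2\,\mathbf j\cdot\nu
=\im\big((\sC_0\nabla z)\nu,\chi z\big)+O(e\|W\|_\phi).
\]
Replacing $\nabla z$ by the distributional gradient of the zero extension changes the first
term by at most $C\|z\|_\Gamma\|\chi z\|_\Gamma\le Ce\|W\|_\phi$. With the unitary Fourier
transform we obtain
\[
\int_\Om\phi^2\,\mathbf j\cdot\nu
=\frac12\int_{\R^d}\chi\,\big(\partial_\nu P(\xi)\hat z\big)\cdot\overline{\hat z}\,d\xi
+O(e\|W\|_\phi),\qquad\partial_\nu=\nu\cdot\nabla_\xi .
\]
The eigenvalues of $P(\xi)+I$ are constant multiples of $|\xi|^2$. So if $P(\xi)b=0$ and
$|b|=1$, then $\chi(\xi)=1$ and
$\frac12(\partial_\nu P(\xi)b)\cdot\bar b=\xi\cdot\nu/|\xi|^2$. This number is positive if
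also $q(\xi)=0$. By compactness, and by ellipticity for large $\xi$,
\[
\tfrac12\chi\,\partial_\nu P+C(q\chi)^2I+C(JP)^2\ge cI\qquad\text{for all $\xi$ and $\nu$.}
\]
Therefore $\int_\Om\phi^2\mathbf j\cdot\nu\ge c\|z\|^2-Ce^2-Ce\|W\|_\phi$. Finally
$\|W\|_\phi\le C\|z\|+\|F\|_\phi$ by \eqref{vF}, and (b) follows when $\delta+\ell^{-1}$ is
small.

(c) Take $s=(x\cdot\nu-t)/\ell$, $\phi=\ell^{-1/2}\jb s^{-1}$ and $m=2+\arctan s$. Then
$\nabla m=\phi^2\nu$ and $\frac14\le m\le4$. Parts (a) and (b) give
\[
c\|W\|_\phi^2+c\|v\|_\Gamma^2
\le4\int_\Om|F||v|+C\|F\|^2+Ch\|W\|_\phi^2+C\ell^{-1}\|v\|_\Gamma^2 .
\]
The last two terms can be absorbed for all $\ell$ above some constant $\ell_1$. The choice
$\ell=\ell_1$ bounds the first term in (c). For the second, take $\ell=\ell_1R$ and a
hyperplane that meets $\Om$. Then $R^{-1}\|v\|^2\le C\|v\|_\phi^2\le C\|W\|_\phi^2$, and
$\|W\|\le\|v\|+\|F\|$.
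\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Commutator estimates}\label{sec-4}

To apply Lemma \ref{lem:flux} we must split a solution into parts that travel in one
direction, and estimate the sources that the splitting creates. This is the task of the
present section.

\subsection{A partition of the propagating frequencies}
For a subspace $X$ let $\xi_X$ be the orthogonal projection of $\xi$ onto $X$. For a face $Y$
we abbreviate $\xi_{\vec Y}$ to $\xi_Y$. A scalar symbol is \emph{$X$-tangential} if it depends
only on $\xi_X$. In the next lemma, $\gamma_Y$ selects the waves that neither graze $Y$ nor
couple to a grazing wave there.

\begin{lemma}\label{lem:symbols}
There exist a compact neighbourhood $\Sigma$ of $\Sigma_0$, a constant $c_1>0$, a
$\vec Y$-tangential symbol $\gamma_Y$ for each face $Y$ with $\dim Y<d$, and finitely many
symbols $\beta$, each tangential to a subspace $X_\beta\ne\{0\}$, with the properties below.
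Here
\[
\cS_\beta:=\{\text{faces }Y:\ X_\beta\not\subset\vec Y\},\qquad
\Sigma_\beta:=\{\xi\in\Sigma:\ \beta(\xi)\ne0\}.
\]
\begin{itemize}
\item[\rm(i)] If $Y$ is a vertex, then $\gamma_Y=1$. If $\vec Z\subset\vec Y$, then
$\gamma_Y=\psi\gamma_Z$ with a $\vec Y$-tangential symbol $\psi$.
\item[\rm(ii)] On $\Sigma$ we have $\sum_\beta\beta=1$ and
$\gamma_Y=\sum_{\beta:\,Y\in\cS_\beta}\beta$.
\item[\rm(iii)] If $Y\in\cS_\beta$, then $\beta=\psi\gamma_Y$ on $\Sigma$ with an
$X_\beta$-tangential symbol $\psi$, and $|\xi-\xi_Y|\ge c_1$ on $\Sigma_\beta$.
\item[\rm(iv)] Each $\beta$ is of one of two types.

\emph{Type 1:} for every $Y\in\cS_\beta$ there is a unit vector $\nu\perp\vec Y$ with
$\xi\cdot\nu\ge c_1$ on $\Sigma_\beta$.

\emph{Type 2}, which occurs only in case \textup{(E)}: $X_\beta=\R\tau$ for a unit tangent
$\tau$ of an edge, and $\xi\cdot\tau\ge c_1$ on $\Sigma_\beta$.
\end{itemize}
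All these objects depend only on $\sC_0$ and on the spaces $\vec Y$.
\end{lemma}

\begin{proof}
Let $\cL$ be the finite set of all intersections of the spaces $\vec Y$. It contains $\{0\}$
and $\R^d$. Fix $C_0\ge1$ such that
\begin{equation}\label{angles}
|\xi-\xi_{X\cap Z}|^2\le C_0\big(|\xi-\xi_X|^2+|\xi-\xi_Z|^2\big)
\qquad\forall X,Z\in\cL,\ \xi\in\R^d .
\end{equation}
Let $\eta_j=\eta^{j+1}$, where $\eta>0$ is small. Let $\vartheta:[0,\infty)\to[0,1]$ be smooth,
equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
\[
\Sigma=\{\dist(|\xi|^2,\cK)\le\eta_d\},\qquad
\vartheta_X(\xi)=\vartheta\big(\dist(|\xi_X|^2,\cK)/\eta_{\dim X}\big)\quad(X\in\cL).
\]
For small $\eta$ the $\vartheta_X$ are symbols, $\vartheta_{\{0\}}=1$, and
$\vartheta_{\R^d}=0$ on $\Sigma$.

We claim that if $\xi\in\Sigma$ and neither of $X,Z\in\cL$ contains the other, then
\begin{equation}\label{meet}
\vartheta_X(\xi)<1\ \text{ and }\ \vartheta_Z(\xi)<1
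\qquad\Longrightarrow\qquad\vartheta_{X\cap Z}(\xi)=0 .
\end{equation}
In case (A), the inequality $\vartheta_X<1$ gives $|\xi-\xi_X|^2\le3\eta_{\dim X}$, and likewise
for $Z$. With $j=\dim(X\cap Z)$, \eqref{angles} yields
$|1-|\xi_{X\cap Z}|^2|\le(6C_0+1)\eta_{j+1}\le\eta_j$, which proves the claim. In case (E), $X$
and $Z$ are distinct edge directions. The set $\{\xi\in\Sigma_0:|\xi_X|^2\in\cK\}$ consists of
the points of the two circles that lie on $X$, and of the points of the larger circle that make
the angle $\theta_c$ with $X$. By \eqref{nonres} these sets are disjoint for $X$ and $Z$. So the
left side of \eqref{meet} never holds if $\eta$ is small.

With products taken over $\cL$, put
\[
\gamma_Y=\prod_{Z\subset\vec Y}\vartheta_Z,\qquad
\beta_X=(1-\vartheta_X)\prod_{Z\subsetneq X}\vartheta_Z .
\]
Then (i) is clear, and $\beta_{\{0\}}=0$. To prove (ii) for the symbols $\beta_X$, fix
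$\xi\in\Sigma$ and mark each $X\in\cL$ independently with probability $1-\vartheta_X(\xi)$. With
probability one, $\R^d$ is marked and, by \eqref{meet}, the marked spaces are closed under
intersection. So there is a smallest marked space. It equals $X$ with probability $\beta_X(\xi)$,
and it is not contained in $\vec Y$ with probability $\gamma_Y(\xi)$. This is (ii).

Let $X\not\subset\vec Y$ and $Z\subset\vec Y$. If $Z\subset X$, then $\vartheta_Z$ is one of the
factors of $\beta_X$. Otherwise \eqref{meet} applies, and since $\vartheta_{X\cap Z}$ is a factor
of $\beta_X$ we get $\beta_X\vartheta_Z=\beta_X$ on $\Sigma$. Hence $\beta_X=\psi\gamma_Y$ on
$\Sigma$, where $\psi$ is obtained from $\beta_X$ by omitting the factors with $Z\subset\vec Y$.
In particular $\vartheta_{\vec Y}>0$ on $\Sigma_{\beta_X}$, so
$|\xi-\xi_Y|^2\ge\eta_{d-1}-\eta_d$ there. This is (iii).

Properties (ii) and (iii) persist when $\beta_X$ is split by an $X$-tangential partition of
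unity, with $X_\beta=X$ for each piece. In case (E) with $\dim X=1$, the symbol $\beta_X$ vanishes
near $\xi_X=0$. Splitting according to the sign of $\xi_X$ gives two symbols of type 2.

In all other cases let $j=\dim X$. On $\Sigma_{\beta_X}$ we have $|\xi-\xi_X|^2\le3\eta_j$, so we
can choose the pieces with $\diam\Sigma_\beta\le4\eta_j^{1/2}$. Let $Y\in\cS_\beta$. On
$\Sigma_\beta$ the factor $\vartheta_{X\cap\vec Y}$ is positive, so
$|\xi-\xi_{X\cap\vec Y}|^2\ge\eta_{j-1}/2$. By \eqref{angles},
\[
|\xi-\xi_Y|^2\ge\frac{\eta_{j-1}}{2C_0}-3\eta_j\ge100\eta_j
\]
for small $\eta$. Taking for $\nu$ the direction of $\xi-\xi_Y$ at any one point of
$\Sigma_\beta$, we see that $\beta$ is of type 1.
\end{proof}

From now on $\chi$ is supported in $\Sigma$. We write $d_\beta=\min_{Y\in\cS_\beta}d_Y$ and
$d_*=\min_{\dim Y<d}d_Y$. Every vertex belongs to $\cS_\beta$.

\subsection{Translation invariance along the faces}
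For a face $Y$ with $\dim Y\ge1$, let $r_Y(x)$ be the distance from $x$ to the union of all faces
that do not contain $Y$.

\begin{lemma}\label{lem:geom}
\textup{(a)} If $y\in\vec Y$ and $|y|<r_Y(x)$, then $x$ and $x+y$ belong to exactly the same faces.

\textup{(b)} For any faces $Y,Z$ we have $d_{Y'}\le C(d_Y+d_Z)$. Here $Y'=Y\cap Z$ if this set is
nonempty, and $Y'$ is an arbitrary face otherwise.

\textup{(c)} For each face $Y_0$ and each $x\in\R^d$ there is a chain of faces
$Y_0\supsetneq Y_1\supsetneq\dots\supsetneq Y_k$, ending in a vertex, such that
\begin{equation}\label{chain}
d_{Y_{j+1}}(x)\le C\big(d_{Y_0}(x)+r_{Y_j}(x)\big),\qquad0\le j<k .
\end{equation}
If $Y_0$ is a $d$-simplex nearest to $x$, the term $d_{Y_0}(x)$ can be omitted.
\end{lemma}

\begin{proof}
(a) Any face $Z$ that meets the open ball $B=B(x,r_Y(x))$ contains $Y$. The barycentric
coordinates of $Z$ that belong to vertices of $Y$ do not vanish on $Z\cap B$, and the others are
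constant in the directions of $\vec Y$. So a segment in $B$ that is parallel to $Y$ and meets $Z$
lies in $Z$.

(b) If $Y\cap Z\ne\emptyset$, this is Hoffman's bound \cite{Hof}: the distance to a nonempty
polyhedron is at most a constant times the largest violation of its defining inequalities. The
resulting estimate is invariant under dilation. If $Y\cap Z=\emptyset$, then $d_Y+d_Z\ge cR$, while
$d_{Y'}\le d_Y+CR$.

(c) Given $Y_j$, choose a face $Z\not\supset Y_j$ with $d_Z(x)=r_{Y_j}(x)$. Let
$Y_{j+1}=Y_j\cap Z$, or a vertex of $Y_j$ if the intersection is empty. Since
$r_{Y_j}\le r_{Y_{j+1}}$, part (b) gives \eqref{chain} by induction. For a nearest $d$-simplex we
have $d_{Y_0}(x)\le r_{Y_0}(x)$.
\end{proof}

The discrete problem is invariant only under lattice translations, so we periodize the symbols.
Choose $k_*$ with $\Sigma\subset B(0,k_*)$, and $\kappa\in C_c^\infty(B(0,2k_*))$ with $\kappa=1$
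on $B(0,k_*)$. Put $\kappa_Y(\xi)=\kappa(\xi_Y)$. For a $\vec Y$-tangential symbol $\psi$, let
$\psi^\sharp$ be the periodization of $\psi(\xi)\kappa(\xi_Y/2)$ with respect to the lattice in
$\vec Y$ that is dual to $\Lambda_Y$. The lattice $\Lambda_Y$ is $h$ times a fixed lattice. Hence,
for small $h$, and with $S_yv=v(\cdot-y)$,
\begin{equation}\label{sharp}
\psi^\sharp(\xi)=\psi(\xi)\ \text{ if }|\xi_Y|\le2k_*,\qquad
\psi^\sharp=\sum_{y\in\Lambda_Y}c_yS_y,\qquad\sum_y|c_y|\jb y^M\le C_M\quad\forall M .
\end{equation}
Indeed, by Poisson summation the $c_y$ are the values of a fixed Schwartz function, multiplied by
the volume of a lattice cell. Define the weight
\[
\alpha:=\big(\delta+\jb{d_\Gamma}^{-1}\big)^{1/4}\le2 .
\]
It is small away from the boundary.

\begin{lemma}\label{lem:inv}
Let $\dim Y\ge1$, let $\psi$ be $\vec Y$-tangential, and let $M\ge0$. For every weight $\phi$,
\[
\|\jb{r_Y}^M[\psi^\sharp,\cE]f\|_\phi\le C\|f\|_\phi,\qquad
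\|\jb{r_Y}^M[\psi^\sharp,\cR]f\|_\phi\le C\|\alpha^2f\|_\phi .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: one translation.} Let $y\in\Lambda_Y$ and $\phi'=\jb{r_Y}^M\phi$. We show that
\begin{equation}\label{shift}
\|[S_y,\cA]f\|_{\phi'}\le C\jb y^{M+N}\|f\|_\phi\qquad\text{for }\cA=\cR,\ \cE .
\end{equation}
Put $O_j=\{r_Y>|y|+j\}$. Outside $O_{10}$ we have $\phi'\le C\jb y^M\phi$. By Lemma
\ref{lem:geom}(a) and \eqref{mesh}, the domain, the coefficients, the impedance and the mesh on
$O_1$ agree with their translates by $\pm y$. Thus $e:=S_y\cR f-\cR S_yf$ is a finite element
function on $O_1\cap\Om$ and vanishes on $O_1\setminus\overline\Om$. It also satisfies
\[
a(e,\varphi)+\ii(\chi e,\varphi)=0\qquad
\text{for all $\varphi\in V_h$ supported in $O_1$.}
\]

Let $\theta_j$ be a cutoff with bounded derivatives that vanishes outside $O_j$ and equals $1$ on
$O_{j+2}$. Set $e_1=I_h(\theta_2e)\in V_h$ and $e_2=e-e_1$. Then $e_2=0$ on $O_5$, and
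\eqref{local} gives
\[
\|e_1\|_{1,\phi}+\|e_2\|_\phi\le C\jb y^N\|f\|_\phi,\qquad
\|e_2\|_{\phi'}\le C\jb y^{M+N}\|f\|_\phi .
\]
Split $\varphi\in V_h$ into $\varphi_1=I_h(\theta_7\varphi)$, which is supported in $O_5$, and
$\varphi_2=\varphi-\varphi_1$, which vanishes on $O_{10}$. Then
\begin{align*}
|a_\chi(e_1,\varphi)|&=|a_\chi(e_1,\varphi_2)-\ii(\chi e_2,\varphi_1)|\\
&\le C\|e_1\|_{1,\phi}\|\varphi_2\|_{1,1/\phi}+C\|e_2\|_{\phi'}\|\varphi_1\|_{1/\phi'}
\le C\jb y^{M+N}\|f\|_\phi\|\varphi\|_{1,1/\phi'} .
\end{align*}
Lemma \ref{lem:infsup} now bounds $\|e_1\|_{1,\phi'}$ by $C\jb y^{M+N}\|f\|_\phi$. This proves
\eqref{shift} for $\cR$.

For $\cE$, apply the functional $J^{-1}[S_y,\cE]f$ to $\varphi\in H^2(\R^d)$. On the part
$\theta_7\varphi$ it equals $a_0(e_1,\theta_7\varphi)+\ii(\chi e,\theta_7\varphi)$, by the
definition of the residual. This is controlled by $\|e_1\|_{1,\phi'}+\|e\|_{\phi'}$. The part
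$(1-\theta_7)\varphi$ vanishes on $O_{10}$, and for it \eqref{local} suffices. So \eqref{shift}
holds for $\cE$ too. Summing by means of \eqref{sharp}, we obtain
\begin{equation}\label{inv0}
\|\jb{r_Y}^M[\psi^\sharp,\cA]f\|_\phi\le C\|f\|_\phi\qquad\text{for }\cA=\cR,\ \cE .
\end{equation}

\emph{Step 2: the factor $\alpha^2$.} Let $\cR_0=(P+\ii\chi)^{-1}$, and note that $\cR_0J^{-1}$
is a symbol. For $v=\cR f$, identity \eqref{resid} gives
\[
\cR f-\cR_0f=\cR_0\big(-1_{\R^d\setminus\Om}(f-\ii\chi v)+\cB v+r\big).
\]
We apply Lemma \ref{lem:res} and \eqref{local}, using that $\jb{d_{\R^d\setminus\Om}}=1$ outside
$\Om$. We also use that $\cR f$ is supported where $\jb{d_\Om}=1$. This yields
\[
\|(\cR-\cR_0)f\|_\phi\le C\big\|\big(\delta+\jb{d_{\R^d\setminus\Om}}^{-1}\big)f\big\|_\phi,
\qquad\|\cR f\|_\phi\le C\|\jb{d_\Om}^{-1}f\|_\phi .
\]
Since $\psi^\sharp$ commutes with $\cR_0$, the function $H=[\psi^\sharp,\cR]f$ obeys both bounds.
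They hold for all weights, so the extra factors can be moved to the left side. Using the first
inside $\Om$ and the second outside, we get $\|\alpha^{-4}H\|_\phi\le C\|f\|_\phi$. By
\eqref{inv0} and the Cauchy--Schwarz inequality,
\[
\|\alpha^{-2}\jb{r_Y}^MH\|_\phi^2
\le\|\alpha^{-4}H\|_\phi\,\|\jb{r_Y}^{2M}H\|_\phi\le C\|f\|_\phi^2 .
\]
It remains to replace $\phi$ by $\alpha^2\phi$.
\end{proof}

The next lemma is the central step. On the right sides of \eqref{comm1} and \eqref{comm2}, each
face $Z$ contributes only through the transversal waves $\gamma_Zw$.

\begin{lemma}\label{lem:comm}
Let $w\in L^2(\R^d)$ have spectrum in $\Sigma$. For every face $Y$ with $\dim Y<d$, for $M=2,3$
and for $\cA=\cR,\cE$,
\begin{equation}\label{comm1}
\|\jb{d_Y}^{-M}\kappa_Y[\gamma_Y,\cA]w\|
\le C\sum_{Z\subsetneq Y}\|\jb{d_Z}^{-M}\gamma_Zw\| .
\end{equation}
For every $\beta$,
\begin{equation}\label{comm2}
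\|\jb{d_\beta}^2\chi[\beta,\cR]w\|
\le C\sum_{Z\in\cS_\beta}\|\alpha^2\jb{d_Z}^{-3}\gamma_Zw\| .
\end{equation}
For every scalar symbol $\psi$ and every weight $\phi$,
\begin{equation}\label{comm3}
\|\jb{d_*}^6\chi[\psi,\cR]w\|_\phi\le C\|\alpha^2w\|_\phi .
\end{equation}
\end{lemma}

\begin{proof}
There are finitely many chains of faces. So for \eqref{comm1} it suffices to fix a chain with
$Y_0=Y$ and to integrate over the set where \eqref{chain} holds. On that set
\begin{equation}\label{onE}
\jb{d_Y}^{-M}\le C\jb{r_{Y_j}}^M\jb{d_{Y_{j+1}}}^{-M},\qquad0\le j<k .
\end{equation}
By Lemma \ref{lem:symbols}(i), $\gamma_{Y_j}=\psi_j\gamma_{Y_{j+1}}$ with a $\vec Y_j$-tangential
$\psi_j$, and $\gamma_{Y_k}=1$. Periodize $\psi_j$ with respect to $Y_j$. By \eqref{sharp},
$\psi_j^\sharp=\psi_j$ on $\Sigma$ and on the support of $\kappa_Y$. The Leibniz rule for
commutators therefore gives
\begin{equation}\label{leibniz}
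\kappa_Y[\gamma_Y,\cA]w=\sum_{j=0}^{k-1}
\kappa_Y\psi_0^\sharp\cdots\psi_{j-1}^\sharp\,[\psi_j^\sharp,\cA]\,\gamma_{Y_{j+1}}w .
\end{equation}
Estimate the $j$th term in the norm whose weight is the right side of \eqref{onE}. The outer
multipliers are bounded in this norm, and Lemma \ref{lem:inv} removes the factor
$\jb{r_{Y_j}}^M$. This proves \eqref{comm1}.

For \eqref{comm2} use the chains that start at a nearest $d$-simplex. Let $l<k$ be the last index
with $X_\beta\subset\vec Y_l$. Then $Y_{j+1}\in\cS_\beta$ for $j\ge l$, and on the set of points
belonging to this chain
\[
\jb{d_\beta}^2\le\jb{d_{Y_{j+1}}}^2\le C\jb{r_{Y_j}}^5\jb{d_{Y_{j+1}}}^{-3},\qquad l\le j<k .
\]
By Lemma \ref{lem:symbols}(iii), $\beta=\psi_l\gamma_{Y_{l+1}}$ on $\Sigma$, where $\psi_l$ is
$X_\beta$-tangential and hence $\vec Y_l$-tangential. So $\chi[\beta,\cR]w$ has an expansion like
\eqref{leibniz}, with $\chi$ in place of $\kappa_Y$ and with indices starting at $l$. Lemma
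\ref{lem:inv} gives \eqref{comm2}.

Finally, every scalar symbol is $\vec K$-tangential for each $K\in\cT_0$, and
$\chi[\psi,\cR]w=\chi[\psi^\sharp,\cR]w$. Since $d_*\le\max_Kr_K$, Lemma \ref{lem:inv} also gives
\eqref{comm3}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stability estimates}\label{sec-5}

In this section we prove \eqref{aim} and deduce the results of Section \ref{sec-2}. Let
$f\in L^2(\Om)$, let $u\in V_h$ satisfy $a(u,\cdot)=(f,\cdot)$ on $V_h$, and put $w=\chi u$. The
definitions of $\cR$, $\cD$ and $\cE$ give
\begin{equation}\label{ids}
u=\cR(f+\ii w),\qquad\cD w=\ii\chi\cR f,\qquad JPu=Jf+J\cB u+\cE(f+\ii w).
\end{equation}
Define
\[
\cF:=R^{-1/2}\|w\|+\sum_{\dim Y<d}\|\jb{d_Y}^{-2}\gamma_Yw\|,\qquad
\cG:=\|u\|_\Gamma+R^{1/2}\|f\| .
\]
We call a nonnegative quantity \emph{negligible} if, for every $\epsilon>0$, it is at most
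$\epsilon\cF+C_\epsilon\cG$ whenever $\delta\le\delta_\epsilon$. The positive constants
$C_\epsilon,\delta_\epsilon$ may depend only on $\epsilon$ and on the data listed in Theorem
\ref{thm:main}. Sums and constant multiples of negligible quantities are negligible, and so are
$\cG$ and $\delta\cF$. A quantity is also negligible if, for every $\epsilon$, it is bounded by
$\epsilon\cF$ plus a negligible quantity that may depend on $\epsilon$. We shall show that $\cF$
itself is negligible.

\subsection{Transversal waves at the boundary}
The commutators of Section \ref{sec-4} are not small near $\Gamma$. There we use unique
continuation from the exterior, where $u$ vanishes.

\begin{lemma}\label{lem:uc}
For all $\ell\ge1$ and $\epsilon>0$ there is $C_{\ell,\epsilon}$ such that, for all $z\in\Gamma$
and $U\in L^2(\R^d)$,
\[
\|U\|_{L^2(B(z,\ell))}\le\epsilon\|U\|_{L^2(B(z,2\ell))}
+C_{\ell,\epsilon}\big(\|JPU\|_{L^2(B(z,2\ell))}+\|U\|_{L^2(B(z,1)\setminus\Om)}\big).
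\]
\end{lemma}

\begin{proof}
Since $\Om$ is Lipschitz and $R\ge1$, the set $B(z,1)\setminus\Om$ contains a ball of fixed radius.
Suppose the lemma is false, and translate $z$ to $0$. We obtain a sequence $U_j$, bounded in
$L^2(B_{2\ell})$, with $\|U_j\|_{L^2(B_\ell)}=1$ and $PU_j\to0$ in $H^{-2}(B_{2\ell})$. Along a
subsequence, $U_j\to0$ in $L^2$ on some fixed ball in $B_1$, and $U_j\to U$ weakly in
$L^2(B_{2\ell})$ and strongly in $H^{-1}(B_{2\ell})$. The interior elliptic estimate
\[
\|V\|_{L^2(B_\ell)}\le C_\ell\big(\|PV\|_{H^{-2}(B_{2\ell})}+\|V\|_{H^{-1}(B_{2\ell})}\big)
\]
shows that the convergence is strong in $L^2(B_\ell)$, so $U\ne0$. But $PU=0$, so $U$ is real
analytic, and it vanishes on a ball. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:Q}
The quantity $Q:=\sum_{\dim Y<d}\|\alpha\jb{d_Y}^{-3}\gamma_Yw\|$ is negligible.
\end{lemma}

\begin{proof}
We first show, by induction on $\dim Y$, that $G_Y:=\|\jb{d_Y}^{-3}\gamma_Yw\|$ is negligible for
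every face $Y\subset\Gamma$. Put $G'=\sum_{Z\subsetneq Y}G_Z$. It is zero for a vertex, and
negligible by the induction hypothesis otherwise. Let $U=\kappa_Y\gamma_Yu$, so that
$\gamma_Yw=\chi U$. By \eqref{ids},
\begin{align}
U&=\kappa_Y\gamma_Y\cR f+\ii\kappa_Y\cR\gamma_Yw+\ii\kappa_Y[\gamma_Y,\cR]w,\label{U}\\
JPU&=\kappa_Y\gamma_Y(Jf+J\cB u+\cE f)+\ii\kappa_Y\cE\gamma_Yw+\ii\kappa_Y[\gamma_Y,\cE]w .\notag
\end{align}
Hence \eqref{local} and \eqref{comm1} give
\begin{equation}\label{U1}
\|\jb{d_Y}^{-2}U\|\le C(\cF+\cG),\qquad
\|\jb{d_Y}^{-3}JPU\|\le C(\cG+\delta\cF+G').
\end{equation}

Next we claim that
\begin{equation}\label{U2}
\|\jb{d_Y}^{-3}U\|_{L^2(\R^d\setminus\Om)}\le C(\cG+G').
\end{equation}
For a vertex, $U=u$ and the left side is zero. Otherwise only the middle term of \eqref{U} needs
attention. The multiplier $\kappa_Y$ is a convolution along $\vec Y$ with a Schwartz kernel, and
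$\cR\gamma_Yw$ is supported in $\overline\Om$. By Lemma \ref{lem:geom}(a), only translations of
length at least $r_Y(x)$ contribute at a point $x\notin\overline\Om$. We may therefore insert the
factor $\jb y^3\jb{r_Y(x)}^{-3}$ in the convolution integral over $y$, which gives
\[
\|\jb{d_Y}^{-3}\kappa_Y\cR\gamma_Yw\|_{L^2(\R^d\setminus\Om)}
\le C\|\jb{d_Y}^{-3}\jb{r_Y}^{-3}\gamma_Yw\|
\le C\sum_{Z\subsetneq Y}\|\jb{d_Z}^{-3}\gamma_Yw\|\le CG'.
\]
The second inequality uses \eqref{chain} with $j=0$, and the third uses Lemma
\ref{lem:symbols}(i). This proves \eqref{U2}.

Apply Lemma \ref{lem:uc} at the points of a maximal $1$-separated subset of $Y$, and sum the
squares. The balls of radius $\ell$ cover $\{d_Y<\ell-1\}$. Those of radius $2\ell$ lie in
$\{d_Y\le2\ell\}$ and overlap at most $C\ell^d$ times. Where $d_Y\ge\ell-1$ we use
$\jb{d_Y}^{-3}\le C\ell^{-1}\jb{d_Y}^{-2}$. With \eqref{U1} and \eqref{U2} we arrive at
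\[
G_Y\le C\|\jb{d_Y}^{-3}U\|
\le(C\ell^{-1}+C_\ell\epsilon)(\cF+\cG)+C_{\ell,\epsilon}(\cG+\delta\cF+G').
\]
Choosing first $\ell$ large and then $\epsilon$ small shows that $G_Y$ is negligible.

Now let $Y$ be any face with $\dim Y<d$. Where $d_Y\ge\ell$ or $d_\Gamma\ge\ell$ we have
$\alpha\jb{d_Y}^{-1}\le2(\delta+\ell^{-1})^{1/4}$. By Lemma \ref{lem:geom}(b), every other point
lies within distance $C\ell$ of a face $Z\subset\Gamma$ that is contained in $Y$ or is a vertex.
For such $Z$ we have $\gamma_Y=\psi\gamma_Z$. Thus
\[
Q\le C(\delta+\ell^{-1})^{1/4}\cF+C_\ell\sum_{Z\subset\Gamma}G_Z
\]
for every $\ell\ge1$, and $Q$ is negligible.
\end{proof}

\subsection{Estimates for the directional components}
Put $\cN:=(\cG+Q)^{1/2}(\cF+\cG+Q)^{1/2}$. By Lemma \ref{lem:Q} and Young's inequality, $\cN$ is
negligible.

\begin{lemma}\label{lem:dir}
For every $\beta$ and every $Y\in\cS_\beta$,
\[
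R^{-1/2}\|\beta w\|+\|\jb{d_Y}^{-2}\beta w\|\le C\cN .
\]
\end{lemma}

\begin{proof}
Let $W=\beta w$ and $F=\cD W$. By Lemma \ref{lem:symbols}(iii),
\begin{equation}\label{Wbd}
\|\jb{d_\beta}^{-2}W\|\le C\cF,\qquad\|\alpha\jb{d_\beta}^{-3}W\|\le CQ .
\end{equation}
For any scalar symbol $\psi$ we have the operator identity
\begin{equation}\label{Dcomm}
\cD\psi=\psi\cD-\chi[\psi,\cR].
\end{equation}
With \eqref{ids} it gives $F=\ii\beta\chi\cR f-\chi[\beta,\cR]w$. The first term has norm at most
$C\|f\|$. By \eqref{comm2}, the second has norm at most $CQ$ with the weight $\jb{d_\beta}^2$.
Using \eqref{local} and \eqref{Wbd}, we find for any fixed scalar symbol $\psi$ that
\begin{equation}\label{work}
\int_\Om|\psi F||\cR\psi W|+\|\psi F\|^2
\le C\big(\|f\|\|w\|+Q\cF+\|f\|^2+Q^2\big)\le C\cN^2 .
\end{equation}

\emph{Symbols of type 1.} Take the vector $\nu\perp\vec Y$ of Lemma \ref{lem:symbols}(iv), and let
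$t$ be the value of $x\cdot\nu$ on $Y$. Then $|x\cdot\nu-t|\le d_Y$. The assertion follows from
Lemma \ref{lem:flux}(c) and \eqref{work} with $\psi=1$. This completes the proof in case (A).

\emph{Symbols of type 2.} Lemma \ref{lem:flux}(c) with $\nu=\tau$ gives
\begin{equation}\label{along}
R^{-1/2}\|W\|+\|\jb{x\cdot\tau-t}^{-1}W\|\le C\cN\qquad\forall t\in\R .
\end{equation}
This settles the case in which $Y$ is a vertex or an edge orthogonal to $\tau$. Any other edge
$Y\in\cS_\beta$ may be crossed by $W$ in both directions. Separating the two directions creates
sources along the edges parallel to $\tau$. We therefore need a function $m$ in Lemma
\ref{lem:flux}(a) that is small on those edges.

Let $\nu$ be the unit normal of $Y$ with $\nu\cdot\tau<0$. Let $t=x\cdot\tau$, and let $s$ be the
signed distance from the line of $Y$, with $\nabla s=\nu$. Then $(s,t)$ are affine coordinates, and
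$Y=\{s=0,\ t_1\le t\le t_2\}$ with $t_2-t_1$ comparable to $R$. Denote the corresponding endpoints
by $y_1,y_2$. With $\ell=\ell_0$ from Lemma \ref{lem:flux}(b), define
\begin{gather*}
e=\min_j|t-t_j|,\qquad\phi_0=\jb e^{-1}+R^{-1/2},\qquad
\theta(t)=\jb{\dist(t,[t_1,t_2])/\ell}^{-4},\\
\phi=\theta(t)^{1/2}\jb{s/\ell}^{-2},\qquad
\Psi(s)=\int_{-\infty}^s\jb{s'/\ell}^{-4}\,ds',\\
m=\theta(t)\,\zeta_1\Big(\frac sR\Big)
\Big(\Psi(s)-\Psi(\infty)\,\zeta_2\Big(\frac{t-t_1}{t_2-t_1}\Big)\Big).
\end{gather*}
Here $\zeta_1\in C_c^\infty(-c_2,c_2)$ equals $1$ near $0$, with a small constant $c_2$ chosen
below. The smooth function $\zeta_2$ equals $0$ on $(-\infty,\frac13]$ and $1$ on
$[\frac23,\infty)$. The weight $\phi$ has scale $\ell$, and differentiation gives
\begin{equation}\label{gradm}
|\nabla m-\phi^2\nu|\le C\phi_0^2,\qquad|\nabla^2m|\le C(\phi^2+\phi_0^2).
\end{equation}
Moreover $\jb{d_Y}^{-2}\le C(\phi+\phi_0)$, and $\|W\|_{\phi_0}\le C\cN$ by \eqref{along}. It
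remains to prove that $\|W\|_\phi\le C\cN$.

Let $d_\tau$ be the distance to the union of the edges parallel to $\tau$. We claim that
\begin{equation}\label{msmall}
|m|+\phi^2\le C\phi_1^2,\qquad\text{where }\phi_1:=\min\{1,\jb{d_\tau}\phi_0\}.
\end{equation}
This is clear if $t\notin[t_1,t_2]$, if $|s|\ge c_2R$, or if $d_\tau\ge c_2e$. In the remaining
case $x$ lies within $Cc_2R$ of $Y$ and within $c_2e$ of an edge $Z$ parallel to $\tau$. For small
$c_2$, Lemma \ref{lem:geom}(b) shows that $Z$ and $Y$ have a common endpoint, and that $x$ lies
within $Cc_2R$ of it. If this endpoint is $y_1$, then $\zeta_2=0$ and $|x-y_1-e\tau|\le c_2e$, so
$s\le-ce$. If it is $y_2$, then $\zeta_2=1$ and $|x-y_2+e\tau|\le c_2e$, so $s\ge ce$. In both
cases $|m|+\phi^2\le C\jb e^{-3}$, which proves \eqref{msmall}.

Put $\phi_2=\alpha\jb{d_*}^{-3}\phi_1$. Since $d_*=\min\{d_\tau,d_\beta\}$, we have
$\phi_2\le C\phi_0+\alpha\jb{d_\beta}^{-3}$. Thus $\|W\|_{\phi_2}\le C\cN$ by \eqref{Wbd}.

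By Lemma \ref{lem:symbols}(iii), $|\xi\cdot\nu|\ge c_1$ on the spectrum of $W$. So we can write
$W=W_++W_-$, where $W_\pm=\psi_\pm W$ has spectrum in $\{\pm\xi\cdot\nu\ge c_1\}$ and $\psi_\pm$
are fixed symbols. Let $v_\pm,F_\pm$ be associated with $W_\pm$ by \eqref{defect}. By
\eqref{Dcomm}, and by \eqref{comm3} with the weight $\alpha^{-2}\phi_2$,
\[
\|F_\pm-\psi_\pm F\|_{\phi_1^2/\phi_2}\le C\|W\|_{\phi_2}\le C\cN .
\]
By \eqref{local}, $\|v_\pm\|_{1,\phi_0}+\|v_\pm\|_{1,\phi_2}\le C\cN$. We have $\phi_2\le2\phi_1$
everywhere and $\phi_1\le\phi_2$ on $\Gamma$. Together with \eqref{work}, these facts give
\[
\int_\Om\phi_1^2|F_\pm||v_\pm|+\|F_\pm\|_{\phi_1}^2+\|v_\pm\|_{\Gamma,\phi_1}^2
+\|v_\pm\|_{1,\phi_0}^2\le C\cN^2 .
\]
Apply Lemma \ref{lem:flux}(b) with the vector $\pm\nu$, replace $\phi^2\nu$ by $\nabla m$ using
\eqref{gradm}, and apply Lemma \ref{lem:flux}(a) with the weight $\phi+\phi_0$. By \eqref{msmall}
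and the last display, the result is
\[
c\|W_\pm\|_\phi^2\le C\cN^2+Ch\|W_\pm\|_\phi^2 .
\]
The last term is absorbed for small $h$, so $\|W\|_\phi\le C\cN$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:symbols}(ii) and Lemma \ref{lem:dir} give $\cF\le C\cN$. So $\cF$ is negligible, and
the choice $\epsilon=\frac12$ shows that $\cF\le C\cG$ for $\delta\le c_0$. By \eqref{ids} and
\eqref{local},
\[
\|u\|\le C(\|f\|+\|w\|)\le C\big(R\|f\|+R^{1/2}\|u\|_\Gamma\big).
\]
The imaginary part of $a(u,u)=(f,u)$ gives $\|u\|_\Gamma^2\le C\|f\|\|u\|$. Young's inequality now
yields \eqref{aim}.

We return to the original variables. Estimate \eqref{aim} says that $\om\|u_h\|\le C\|f\|$ when
$g=0$. Hence \eqref{fem} is uniquely solvable. For all $v\in H^1(\Om)$ we have
\begin{equation}\label{energy}
c\|v\|_E^2\le\re a(v,v)+2\om^2\|v\|^2,\qquad c\,\om\|v\|_\Gamma^2\le\im a(v,v).
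\end{equation}
These inequalities give \eqref{stab} for $g=0$. Since $a(v,z)=a(\bar z,\bar v)$, the same bound
holds for the adjoint problem.

Given $v\in V_h$, let $z_h\in V_h$ solve $a(\varphi,z_h)=(\varphi,v)$ for all $\varphi\in V_h$. Then
\[
\|v\|^2=a(v,z_h),\qquad\|z_h\|_E+\om\|z_h\|_\Gamma\le C\|v\| .
\]
For $v=u_h$ this yields $\om\|u_h\|\le C(\|f\|+\|g\|_\Gamma)$, and \eqref{energy} gives
\eqref{stab}. For arbitrary $v$ it yields $\|v\|\le C\sup_\varphi|a(v,\varphi)|/\|\varphi\|_E$, and
\eqref{energy} gives \eqref{infsup}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pde}]
Use linear elements on the uniform refinements of $\cT_0$, and assume that the contrast is at most
$c_0/2$. Fix $\om$ and let $n\to\infty$. By \eqref{stab}, a subsequence of the $u_h$ converges
weakly in $H^1(\Om)$. The limit is a weak solution and satisfies \eqref{stab}. In the same way
\eqref{infsup} gives a solution for every right side in the dual of $H^1(\Om)$. By \eqref{energy}
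and the compactness of $H^1(\Om)\subset L^2(\Om)$, the operator of the problem is Fredholm of index
zero. Being surjective, it is injective.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Error estimates}\label{sec-6}

We close by converting stability into an error bound that is valid in the whole range
\eqref{delta}. The method is the elliptic projection argument of Feng and Wu \cite{FW}.

By \eqref{energy}, the form $b(u,v):=a(u,v)+2\om^2(u,v)$ is coercive in $\|\cdot\|_E$, uniformly in
$\om$. It is also uniformly continuous. For $F\in L^2(\Om)$ let $z_F\in H^1(\Om)$ solve
$b(v,z_F)=(v,F)$ for all $v\in H^1(\Om)$, and set
\[
\eta_h:=\sup_{\|F\|=1}\ \inf_{v_h\in V_h}\|z_F-v_h\|_E .
\]

\begin{theorem}\label{thm:error}
Under the assumptions of Theorem \ref{thm:main} and Corollary \ref{cor:pde},
\[
\|u-u_h\|_E\le C(1+\om^2\eta_h)\inf_{v_h\in V_h}\|u-v_h\|_E .
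\]
\end{theorem}

\begin{proof}
Define $\tilde u_h\in V_h$ by $b(u-\tilde u_h,v_h)=0$ for all $v_h\in V_h$. C\'ea's lemma and
duality give
\[
\|u-\tilde u_h\|_E\le C\inf_{v_h\in V_h}\|u-v_h\|_E,\qquad
\|u-\tilde u_h\|\le C\eta_h\|u-\tilde u_h\|_E .
\]
Galerkin orthogonality gives $a(\tilde u_h-u_h,v_h)=2\om^2(u-\tilde u_h,v_h)$. By \eqref{stab},
$\|\tilde u_h-u_h\|_E\le C\om^2\|u-\tilde u_h\|$. The triangle inequality finishes the proof.
\end{proof}

\begin{remark}
Suppose that the coercive problem satisfies $\|z_F\|_{H^2(\Om)}\le C\|F\|$, and that
$\|u\|_{H^2(\Om)}\le\om M$. Then $\eta_h\le Ch$, and Theorem \ref{thm:error} becomes
\[
\|u-u_h\|_E\le C(\om h+\om^3h^2)M .
\]
This is the one-dimensional estimate of \cite{IB1}, under the same kind of mesh condition. The
pollution term remains. On uniformly refined meshes, a condition such as $\om^3h^2\le C$ thus
concerns accuracy and is not needed for stability.
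\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
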